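\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\dif}{\,\mathrm{d}}

\title[Arithmetic means of Riemann sums]{Arithmetic means of Riemann sums: the Marcinkiewicz--Salem conjecture and the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the arithmetic means of the Riemann sums of every function in $L^2(\TT)$ converge almost everywhere, as conjectured by Marcinkiewicz and Salem in 1940. More precisely, the corresponding maximal function is bounded on $L^p(\TT)$ if and only if $p>p_0$, where $p_0=1.42145\ldots$ solves $p^p(p-1)^{2-p}=1$. For every $p<p_0$ there is a function in $L^p(\TT)$ whose means diverge almost everywhere. The same exponent governs averages over Farey fractions.
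\end{abstract}

\maketitle

\section{Introduction and notation}

The question whether a Lebesgue integral can be recovered from Riemann sums dates from the 1930s. For $f\in L^1(\TT)$, where $\TT=\RR/\ZZ$, and $n\in\NN$ let
\[
R_nf(x)=\frac1n\sum_{r=0}^{n-1}f\Big(x+\frac rn\Big).
\]
Jessen \cite{Je} proved that $R_{n_i}f\to\int f$ almost everywhere along any increasing sequence in which each term divides the next. Marcinkiewicz and Zygmund \cite{MZ} and Ursell \cite{Ur} showed that the full sequence may diverge, and Rudin \cite{Ru} showed that this happens even for bounded $f$. In 1940 Marcinkiewicz and Salem \cite{MS} considered the arithmetic means
\[
A_Nf=\frac1N\sum_{n=1}^NR_nf.
\]
They proved almost everywhere convergence under a smoothness condition which amounts to $\sum_k|\hat f(k)|^2\log\log(|k|+3)<\infty$, and conjectured that $f\in L^2(\TT)$ is enough. Bourgain \cite{Bo} proved the analogous statement for the logarithmic means $(\log N)^{-1}\sum_{n\le N}n^{-1}R_nf$. We refer to \cite{We1} for further partial results, and to \cite{RW} and \cite[Chapter 11]{We2} for surveys. To our knowledge the conjecture itself has remained open.

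In this article we prove the conjecture, and we find the exponent below which its $L^p$ version is false. We treat it as a question about estimates independent of the dimension. Indeed, the operators $R_\ell$, with $\ell$ prime, average over independent coordinates, and the integers $n\le N$ correspond to the lattice points of the simplex $\sum_\ell a_\ell\log\ell\le\log N$, whose dimension grows with $N$. This allows us to use the strategy developed by Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW} for discrete cubes.

\subsection{Maximal estimates}
Let $A_*f=\sup_{N\in\NN}A_N|f|$. The function $p\log p+(2-p)\log(p-1)$ increases on $(1,2]$ from $-\infty$ to $2\log2$. Hence the equation
\[
p^p(p-1)^{2-p}=1
\]
has exactly one root $p_0\in(1,2)$, and $p_0=1.42145\ldots$. Our main result is the following.

\begin{theorem}\label{thm:1}
For every $p\in(p_0,\infty]$ there is $C_p>0$ such that $\|A_*f\|_{L^p}\le C_p\|f\|_{L^p}$ for all $f\in L^p(\TT)$.
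\end{theorem}

The estimate of \cite{BMSW} for cubes was restricted to $p>3/2$. That restriction has since been removed \cite{MSW}, and discrete Euclidean balls also satisfy dimension-free bounds for all $p>1$, see \cite{HNW,JS}. The restriction in Theorem \ref{thm:1} cannot be removed. To state this in a slightly stronger form, let $\mathcal F_N$ be the set of reduced fractions in $[0,1)$ with denominator at most $N$, and put
\[
F_Nf(x)=\frac1{|\mathcal F_N|}\sum_{y\in\mathcal F_N}f(x+y),\qquad F_*f=\sup_{N\in\NN}F_N|f|.
\]
Since $|\mathcal F_N|\simeq N^2$, we have $F_N|f|\lesssim N^{-2}\sum_{n\le N}nR_n|f|$, and therefore
\begin{equation}\label{eq:farey}
F_*f\lesssim A_*f.
\end{equation}

\begin{theorem}\label{thm:2}
The operators $A_*$ and $F_*$ are unbounded on $L^{p_0}(\TT)$. For every $p\in[1,p_0)$ there is a nonnegative $f\in L^p(\TT)$ such that $A_*f=F_*f=\infty$ almost everywhere.
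\end{theorem}

\subsection{Applications}
The case $p=2$ of the next theorem contains the Marcinkiewicz--Salem conjecture.

\begin{theorem}\label{thm:3}
Let $p>p_0$ and $f\in L^p(\TT)$. Then for almost every $x\in\TT$ we have
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\Big|R_nf(x)-\int_\TT f\Big|=0\qquad\text{and}\qquad\lim_{N\to\infty}F_Nf(x)=\int_\TT f.
\]
In particular $A_Nf\to\int_\TT f$ almost everywhere.
\end{theorem}

Thus for almost every $x$ the Riemann sums converge to the integral along a set of indices of natural density one. We do not decide whether Theorem \ref{thm:3} holds at the single exponent $p=p_0$.

\subsection{Overview of the methods}
The scheme taken from \cite{BMSW} has three steps.
\begin{enumerate}
\item Compare the averages with a diffusion semigroup, using multiplier estimates independent of the dimension.
\item Subdivide each dyadic block of parameters into $2^j$ equal parts, as in the Rademacher--Menshov inequality, and gain a power of $2^{-j}$ from the regularity of the multiplier in the parameter.
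\item Add up the blocks by almost orthogonality, an idea that goes back to Carbery \cite{Ca}.
\end{enumerate}
Here the parameter is $u=\log N$. Bourgain's paper \cite{Bo} already exploits the independence of the primes to handle logarithmic means. The additional difficulty for $A_N$ lies in the second step.

The multiplier of $A_N$ at $k$ is the mean value of the multiplicative function $n\mapsto\ind{n\mid k}$. In Section \ref{sec:3} we estimate it by the method of Hal\'asz \cite{Ha}. This gives regularity of order $1-1/\pi$ in $u$, an exponent that comes from the Lipschitz estimates for mean values of Granville and Soundararajan \cite{GS}. The second step requires an order greater than $1/2$, and the conjecture follows in Section \ref{sec:4}.

To reach $p_0$ we use positivity instead of the Fourier transform. For $q\in(1,2]$ let
\[
w_q=q^{-2/q}(q')^{-2/q'}.
\]
A direct computation shows that
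\begin{equation}\label{eq:w}
w_q<1/q'\iff q^q(q-1)^{2-q}>1\iff q>p_0,
\end{equation}
and that $w_{p_0}=1/p_0'$. The number $w_q$ measures how efficiently a conditional expectation can move mass in one direction through a chain of disjoint sets, see Lemma \ref{lem:chain}. In Section \ref{sec:2} we let every prime realize this efficiency, which produces the counterexample. In Section \ref{sec:5} an induction on scales shows that nothing essentially worse can occur.

\subsection{Notation}
\begin{itemize}
\item The letter $\ell$ always denotes a prime, and $q'=q/(q-1)$.
\item We write $X\lesssim Y$ if $X\le CY$, and $X\simeq Y$ if $X\lesssim Y\lesssim X$. The constant $C$ may depend on the Lebesgue exponents and on the parameter $\kappa$ of Section \ref{sec:5}, but never on the scales or on the functions.
\item We use the following standard consequences of the prime number theorem, see \cite{MV}:
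\begin{align}
\sum_{t\le\log\ell\le t+1}\frac{\log\ell}{\ell}&\lesssim1&&(t\in\RR),\label{eq:p1}\\
\sum_{\log\ell\le t}\frac1\ell&=\log t+c_0+O(t^{-2})&&(t\ge1/2).\label{eq:p2}
\end{align}
We put $m_{a,b}=\sum_{a<\log\ell\le b}\ell^{-1}$. Thus $m_{a,b}=\log(b/a)+O(1)$ for $1/2\le a\le b$.
\item The operator $R_n$ is the conditional expectation onto $1/n$-periodic functions. It multiplies $\hat f(k)$ by $\ind{n\mid k}$, and $R_aR_b=R_{\operatorname{lcm}(a,b)}$.
\item On $\RR$ we use the Fourier transform $\hat\varphi(\tau)=\int\varphi(u)e^{i\tau u}\dif u$, and we write $\varphi_h(u)=h^{-1}\varphi(u/h)$. We fix a Schwartz function $\varphi\ge0$ which is positive on $[0,2]$, with $\hat\varphi(0)=1$ and $\operatorname{supp}\hat\varphi\subseteq[-1,1]$. A suitable multiple of the square of the Fourier transform of an even nonnegative bump on $[-1/2,1/2]$ will do.
\item Let $\DD=\{4,8,16,\ldots\}$. For $j\in\NN$ let $\DD_j=\{U\in\DD:2^{-j}U\ge1/2\}$.
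\end{itemize}

\section{Proof of Theorem \ref{thm:2}}\label{sec:2}

In this section $p=p_0$ and $w=w_p=1/p'$, until the last paragraph.

\subsection{Construction of the test function}
Fix a large $U$ and let $Q=\prod_{\log\ell\le U}\ell$. Write $x\in[0,1)$ as $x=(a+y)/Q$ with $a\in\{0,\ldots,Q-1\}$ and $y\in[0,1)$. The residues $a\bmod\ell$ for $\ell\mid Q$, together with $y$, are independent and uniformly distributed.

Let $n\mid Q$. As $r$ runs over the residues modulo $n$, the translation $x\mapsto x+r/n$ fixes $y$ and the residues modulo the primes $\ell\nmid n$, and produces every choice of residues modulo the primes $\ell\mid n$ exactly once. It changes all the latter residues precisely when $(r,n)=1$.

Let $z_\ell\in\{0,1\}$ be a function of $a\bmod\ell$ that equals $1$ with probability $\gamma_\ell=\lfloor\ell/p\rfloor/\ell\in(0,1)$. Put
\[
\theta_\ell(0)=\big(p(1-\gamma_\ell)\big)^{-1/p},\qquad\theta_\ell(1)=(p'\gamma_\ell)^{-1/p},\qquad\Theta=\prod_{\ell\mid Q}\theta_\ell(z_\ell).
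\]
Then $\EE\,\theta_\ell(z_\ell)^p=1$, so that $\EE\,\Theta^p=1$. Let $v\in[0,U)$ be defined by
\[
v\equiv Uy+\sum_{\ell\mid Q}z_\ell\log\ell\pmod U.
\]
The variable $v$ is uniformly distributed and independent of $a$. We take
\[
f=\Theta\cdot\ind{[0,1]}(v),\qquad\text{so that}\qquad\|f\|_{L^p}^p=1/U.
\]

\subsection{The lower bound}
Let $n$ be squarefree with $v-1\le\log n\le v$, and suppose that $z_\ell=1$ for all $\ell\mid n$. A translation by $r/n$ which turns all these $z_\ell$ into $0$ has $(r,n)=1$, and it replaces $v$ by $v-\log n\in[0,1]$. The proportion of such $r$ is $\prod_{\ell\mid n}(1-\gamma_\ell)$. Taking $N=\lfloor e^v\rfloor$ we obtain
\[
F_*f\gtrsim\Theta\sum_{v-1\le\log n\le v}\frac{\mu^2(n)}n\prod_{\ell\mid n}\frac{z_\ell(1-\gamma_\ell)\theta_\ell(0)}{\theta_\ell(1)}.
\]
Multiply by $\Theta^{p-1}$ and take the expectation for fixed $v$. By independence each prime $\ell\mid n$ contributes the factor
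\[
\omega_\ell=(1-\gamma_\ell)\theta_\ell(0)\,\gamma_\ell\theta_\ell(1)^{p-1}
=(1-\gamma_\ell)^{1/p'}\gamma_\ell^{1/p}p^{-1/p}(p')^{-1/p'}=w+O(1/\ell),
\]
and $0<\omega_\ell\le1$. Since $\Theta^{p-1}$ has norm one in $L^{p'}$, H\"older's inequality gives
\begin{equation}\label{eq:lower}
\frac{\|F_*f\|_{L^p}^p}{\|f\|_{L^p}^p}\gtrsim\int_0^U\beta(v)^p\dif v,\qquad\text{where}\quad\beta(v)=\sum_{v-1\le\log n\le v}\frac{\mu^2(n)}n\prod_{\ell\mid n}\omega_\ell.
\end{equation}

We claim that for $V\ge1$ we have
\[
W(V):=\sum_{\log n\le V}\frac{\mu^2(n)}n\prod_{\ell\mid n}\omega_\ell\simeq V^w.
\]
The upper bound follows from $\prod_{\log\ell\le V}(1+\omega_\ell/\ell)\simeq V^w$. For the lower bound, expand the same product over $\log\ell\le cV$ and normalize its terms to a probability distribution on squarefree $n$. By \eqref{eq:p1} the mean of $\log n$ is $O(cV)$. If $c$ is a small constant, Markov's inequality puts half of the mass on $\log n\le V$, which proves the claim.

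Consequently, for a sufficiently large constant $D$ and all $V\ge1$,
\[
\int_V^{DV}\beta(v)\dif v\ge W(DV-1)-W(V)\gtrsim V^w.
\]
By H\"older's inequality $\int_V^{DV}\beta^p\gtrsim V^{pw-(p-1)}=1$. Hence the right side of \eqref{eq:lower} is $\gtrsim\log U$. Thus $F_*$ is unbounded on $L^{p_0}$, and so is $A_*$ by \eqref{eq:farey}.

Now let $1\le p<p_0$. Stein's maximal principle \cite{St} states that, for $1\le p\le2$, a sequence of bounded translation invariant operators on $L^p(\TT)$ whose maximal function is finite almost everywhere for every $f\in L^p(\TT)$ satisfies a weak type $(p,p)$ maximal inequality. For $F_*$ this is impossible, since interpolation with $L^\infty$ would give boundedness on $L^{p_0}$. So there is a nonnegative $g\in L^p(\TT)$ with $F_*g=\infty$ on a set of positive measure. If $(y_i)$ enumerates the rationals, then $f=\sum_i2^{-i}g(\cdot+y_i)$ satisfies $F_*f=\infty$ almost everywhere. In view of \eqref{eq:farey} the proof of Theorem \ref{thm:2} is complete. \qed

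\section{Fourier transform estimates}\label{sec:3}

Fix $j\in\NN$ and $U\in\DD_j$, and put $L=2^j$ and $h=U/L\ge1/2$. Let
\[
\alpha=1-\frac1\pi,\qquad\sigma=\alpha-\frac12>0.
\]
For a sequence $\chi=(\chi_\ell)$ with values in $[0,1]$ define
\[
D_{a,b}(\tau)=\exp\Big(\sum_{a<\log\ell\le b}\frac{\chi_\ell\ell^{i\tau}-1}\ell\Big),\qquad
G_{a,b}(\tau)=\sum_{a<\log\ell\le b}\frac{\chi_\ell\log\ell}\ell\,\ell^{i\tau},
\]
and
\[
\Psi_\chi(\tau)=\hat\varphi(h\tau)G_{h,U}(\tau)D_{h,U}(\tau)-\hat\varphi(2h\tau)G_{2h,U}(\tau)D_{2h,U}(\tau)D_{h,2h}(0).
\]
This function vanishes for $|\tau|>1/h$. We write $\Psi_1$ when all $\chi_\ell=1$. The following proposition contains the estimates that we need.

\begin{proposition}\label{prop:fourier}
Let $\delta=\sum_{h<\log\ell\le U}(1-\chi_\ell)/\ell$. Then
\begin{equation}\label{eq:fourier}
\begin{split}
\|\Psi_\chi\|_{L^2(\RR)}&\lesssim h^{1/2}L^{-\sigma},\\
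\|\Psi_\chi-\Psi_1\|_{L^2(\RR)}&\lesssim(\delta^{1/2}+\delta)\,h^{1/2}L^{-\sigma}.
\end{split}
\end{equation}
\end{proposition}

It rests on two lemmas of a kind familiar from Hal\'asz's method.

\begin{lemma}\label{lem:euler}
For $|\tau|\le1/h$ we have $|D_{2h,U}(\tau)|\lesssim(1+U|\tau|)^{-\alpha}$.
\end{lemma}

\begin{proof}
Since $|D_{2h,U}|\le1$, we may assume that $U|\tau|>2$. Then $a=2/|\tau|\in[2h,U)$. Let $y(s)=\max\{\cos s,0\}-1$. This is a nonpositive periodic Lipschitz function with mean value $-\alpha$. Using $0\le\chi_\ell\le1$, and then partial summation with \eqref{eq:p2}, we get
\[
\log|D_{2h,U}(\tau)|\le\sum_{a<\log\ell\le U}\frac{y(\tau\log\ell)}\ell=\int_a^Uy(\tau t)\frac{\dif t}t+O\big(a^{-2}+|\tau|a^{-1}\big).
\]
The error is $O(1)$, because $a\ge1$ and $|\tau|\le2$. The integral equals $\int_2^{U|\tau|}y(s)s^{-1}\dif s=-\alpha\log(U|\tau|)+O(1)$.
\end{proof}

\begin{lemma}\label{lem:mean}
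If $(c_\ell)$ is finitely supported and $|c_\ell|\le1$, then
\[
\int_{-2}^2\Big|\sum_\ell\frac{c_\ell\log\ell}\ell\,\ell^{i\tau}\Big|^2\dif\tau\lesssim\sum_\ell\frac{|c_\ell|\log\ell}\ell.
\]
\end{lemma}

\begin{proof}
The Fourier transform of $\ind{[0,1]}$ is bounded away from zero on $[-2,2]$. By Plancherel's theorem the left side is therefore at most a constant times
\[
\int_\RR\Big(\sum_{u-1\le\log\ell\le u}\frac{|c_\ell|\log\ell}\ell\Big)^2\dif u.
\]
We bound one of the two factors by \eqref{eq:p1} and integrate the other.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
Write $D_1,G_1$ for $D_{h,2h},G_{h,2h}$, and $D_2,G_2$ for $D_{2h,U},G_{2h,U}$. Then
\begin{equation}\label{eq:psi}
\Psi_\chi(\tau)=D_2(\tau)Y(\tau)G_2(\tau)+D_2(\tau)\hat\varphi(h\tau)D_1(\tau)G_1(\tau),
\end{equation}
where $Y(\tau)=\hat\varphi(h\tau)D_1(\tau)-\hat\varphi(2h\tau)D_1(0)$. Below we take $|\tau|\le1/h$, and all norms are over this interval.

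By \eqref{eq:p1} we have $|G_1|\lesssim h$. Also $|D_1|\le1$ and $|D_1'|=|G_1D_1|\lesssim h$. Since $Y(0)=0$, it follows that $|Y(\tau)|\lesssim h|\tau|$. Lemmas \ref{lem:euler} and \ref{lem:mean} now give
\[
|D_2Y|\lesssim L^{-\alpha},\qquad\|G_2\|_{L^2}\lesssim U^{1/2},\qquad\|D_2\|_{L^2}\lesssim U^{-1/2},
\]
where the last bound uses $2\alpha>1$. The two terms in \eqref{eq:psi} thus have norms $\lesssim U^{1/2}L^{-\alpha}=h^{1/2}L^{-\sigma}$ and $\lesssim hU^{-1/2}=h^{1/2}L^{-1/2}$. As $\sigma<1/2$, this proves the first estimate.

For the second, replace $\chi_\ell$ by $1-s(1-\chi_\ell)$ with $s\in[0,1]$. All the bounds above hold uniformly in $s$. We have $\partial_sD_i=-X_iD_i$, where $X_i(\tau)$ is the sum of $(1-\chi_\ell)\ell^{i\tau-1}$ over the corresponding primes. Clearly $|X_i|\le\delta$ and $|X_1'|\le2h\delta$. Hence $\partial_sY$, which vanishes at $\tau=0$, satisfies $|\partial_sY(\tau)|\lesssim\delta h|\tau|$. Moreover $|\partial_sG_1|\le2h\delta$, and $\|\partial_sG_2\|_{L^2}\lesssim(U\delta)^{1/2}$ by Lemma \ref{lem:mean}. So differentiating any one factor in \eqref{eq:psi} multiplies the previous bound by $O(\delta)$ or $O(\delta^{1/2})$. Integration in $s$ completes the proof.
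\end{proof}

\section{Maximal estimates: proof of Theorem \ref{thm:1} for $p\ge2$}\label{sec:4}

\subsection{A diffusion adapted to the primes}
For $t\ge1/2$ let
\[
P_t=\exp\Big(-\sum_{\log\ell\le t}\frac{I-R_\ell}\ell\Big),\qquad P_*f=\sup_{t\ge1/2}P_t|f|.
\]
Note that $P_{1/2}=I$. The multiplier of $P_t$ is
\[
\mathfrak p_t(k)=\exp\Big(-\sum_{\log\ell\le t,\ \ell\nmid k}\frac1\ell\Big).
\]

\begin{lemma}\label{lem:diff}
Let $q\in(1,\infty)$. Then
\begin{equation}\label{eq:doob}
\|P_*f\|_{L^q}\le q'\|f\|_{L^q}.
\end{equation}
Moreover, if $1/2\le h\le U$ and $g=P_hf$, then
\begin{equation}\label{eq:energy}
\sum_{h<\log\ell\le U}\frac{\|g\|_{L^q}^q-\|R_\ell g\|_{L^q}^q}\ell\le2(1+m_{h,U})\big(\|P_hf\|_{L^q}^q-\|P_Uf\|_{L^q}^q\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $R_\ell$ is a projection, $e^{-(I-R_\ell)/\ell}=(1-\rho_\ell)I+\rho_\ell R_\ell$ with $\rho_\ell=1-e^{-1/\ell}\in[1/(2\ell),1/\ell]$. Select each prime $\ell$ independently with probability $\rho_\ell$, and let $n_t$ be the product of the selected primes with $\log\ell\le t$. Then $P_t=\EE R_{n_t}$. For every selection the $n_t$ form a divisibility chain, so $R_{n_t}|f|$ is a reverse martingale. The inequalities of Doob and Minkowski give \eqref{eq:doob}.

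Next let $n=n_U/n_h$, let $\nu$ be the number of its prime factors, and put $e_\ell=\|g\|_{L^q}^q-\|R_\ell g\|_{L^q}^q\ge0$. We have $P_Uf=\EE R_ng$, and $\|R_ng\|_{L^q}\le\|R_\ell g\|_{L^q}$ whenever $\ell\mid n$. Therefore
\[
\|g\|_{L^q}^q-\|P_Uf\|_{L^q}^q\ge\EE\big(\|g\|_{L^q}^q-\|R_ng\|_{L^q}^q\big)\ge\EE\sum_{\ell\mid n}\frac{e_\ell}\nu.
\]
Conditionally on $\ell\mid n$, the mean of $\nu$ is at most $1+m_{h,U}$. By Jensen's inequality the right side is at least $(1+m_{h,U})^{-1}\sum_\ell\rho_\ell e_\ell$, which gives \eqref{eq:energy}.
\end{proof}

\subsection{Subdivision of the dyadic blocks}
We work with functions $F(x,u)$ on $\TT\times\RR$. The operators $R_n$ act in $x$, and we put $S_nF(x,u)=F(x,u-\log n)$. For $1/2\le a\le b$ define the commuting positive operators
\[
\Pi_{a,b}=\exp\Big(\sum_{a<\log\ell\le b}\frac{R_\ell S_\ell-I}\ell\Big),\qquad B_{a,b}=\sum_{a<\log\ell\le b}\frac{\log\ell}\ell R_\ell S_\ell.
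\]
For $1/2\le h\le U$ let
\[
K_{U,h}f=B_{h,U}\Pi_{h,U}(P_hf\otimes\varphi_h).
\]
This is a combination of finitely many functions $R_nf(x)$, with coefficients that are continuous in $u$, so the suprema below are measurable. Note that $K_{U,U}=0$. For $j\in\NN$ put
\[
\calD_jf(x)=\sup_{U\in\DD_j}\sup_{u\in\RR}\big|K_{U,2^{-j}U}f(x,u)-K_{U,2^{1-j}U}f(x,u)\big|.
\]
The next lemma plays the role of the Rademacher--Menshov inequality in \cite{BMSW}.

\begin{lemma}\label{lem:red}
For every $p\in(1,\infty)$ we have $\|A_*\|_{L^p\to L^p}\lesssim1+\sum_{j\ge1}\|\calD_j\|_{L^p\to L^p}$.
\end{lemma}

\begin{proof}
Let $f\ge0$. Splitting $[1,N]$ according to the integer part of $\log(N/n)$ gives
\[
A_*f\le2\sup_u\sum_{u-1<\log n\le u}\frac{R_nf}n.
\]
Every $n$ is uniquely a product $ab$ of coprime factors with $a$ squarefree and $b$ powerful, which means that $\ell\mid b$ implies $\ell^2\mid b$. Hence
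\[
A_*f\le2\sum_{b\text{ powerful}}\frac{\mathcal N(R_bf)}b,\qquad\text{where}\quad\mathcal Ng=\sup_u\sum_{u-1<\log a\le u}\frac{\mu^2(a)}aR_ag.
\]
The sum of $1/b$ over powerful $b$ converges, so it suffices to bound $\mathcal Ng$ for $g\ge0$.

The values $u\le2$ contribute at most $\sum_{a\le7}R_ag$. If $u>2$, choose $U\in\DD$ with $U/2<u\le U$. Expanding the exponential and using $\log a=\sum_{\ell\mid a}\log\ell$ for squarefree $a$, we find
\[
K_{U,1/2}\,g(x,u)\ge e^{-m_{1/2,U}}\sum_{\log a\le U}\frac{\mu^2(a)\log a}aR_ag(x)\,\varphi_{1/2}(u-\log a).
\]
Here $e^{m_{1/2,U}}\simeq U$. If $u-1<\log a\le u$, then $\log a>U/4$ and $\varphi_{1/2}(u-\log a)\gtrsim1$. So the sum in the definition of $\mathcal Ng$ is $\lesssim K_{U,1/2}\,g(x,u)$. Telescoping over $h=1/2,1,\ldots,U$ shows that this is at most $\sum_j\calD_jg(x)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1} for $p\ge2$}
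By Lemma \ref{lem:red} and interpolation with the trivial $L^\infty$ bound for $A_*$, it is enough to prove the following estimate.

\begin{proposition}\label{prop:L2}
For all $j\in\NN$ we have $\|\calD_jf\|_{L^2}\lesssim j^{3/2}2^{-\sigma j}\|f\|_{L^2}$.
\end{proposition}

\begin{proof}
Let $U\in\DD_j$, $L=2^j$ and $h=U/L$. For $k\in\ZZ$ let $\chi(k)_\ell=\ind{\ell\mid k}$. With $\chi=\chi(k)$ we have $\mathfrak p_{2h}(k)=\mathfrak p_h(k)D_{h,2h}(0)$. Hence the Fourier transform in $u$ of $(K_{U,h}-K_{U,2h})f$ equals
\[
\sum_{k\in\ZZ}\hat f(k)\mathfrak p_h(k)\Psi_{\chi(k)}(\tau)e^{2\pi ikx}=\Psi_1(\tau)P_hf(x)+E_U(x,\tau),
\]
where $E_U$ is the same sum with $\Psi_{\chi(k)}-\Psi_1$ in place of $\Psi_{\chi(k)}$. Both terms vanish for $|\tau|>1/h$. Fourier inversion, the Cauchy--Schwarz inequality and the first estimate in \eqref{eq:fourier} give
\begin{equation}\label{eq:split}
\calD_jf(x)\lesssim L^{-\sigma}P_*f(x)+\Big(\sum_{U\in\DD_j}\frac1h\int_\RR|E_U(x,\tau)|^2\dif\tau\Big)^{1/2}.
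\end{equation}
The first term is controlled by \eqref{eq:doob}.

Let $\delta=\delta_U(k)$ be the quantity from Proposition \ref{prop:fourier} for $\chi=\chi(k)$. Then $\mathfrak p_U(k)=e^{-\delta}\mathfrak p_h(k)$ and $\delta\le m_{h,U}\lesssim j$. Therefore
\[
\mathfrak p_h(k)^2(\delta+\delta^2)\lesssim j^2\,\mathfrak p_h(k)(1-e^{-\delta})=j^2\big(\mathfrak p_{U/L}(k)-\mathfrak p_U(k)\big).
\]
Since $\mathfrak p_t(k)\in[0,1]$ is nonincreasing in $t$, the last differences sum to at most $j$ over $U\in\DD_j$. By Plancherel's theorem on $\TT$ and the second estimate in \eqref{eq:fourier}, the square of the $L^2$ norm of the last term in \eqref{eq:split} is $\lesssim j^3L^{-2\sigma}\|f\|_{L^2}^2$.
\end{proof}

\section{Maximal estimates: proof of Theorem \ref{thm:1} for $p_0<p<2$}\label{sec:5}

We fix $q\in(p_0,2]$ and show that the norm of $\calD_j$ on $L^q$ grows more slowly than any positive power of $2^j$. In this section $\|\cdot\|$ is the norm of $L^q(\TT)$ or of $L^q(\TT\times\RR)$, and $\langle\cdot,\cdot\rangle$ is the corresponding pairing. For $\theta\in[0,1]$ let
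\[
T_\ell=\theta R_\ell+(1-\theta)I,\qquad\Pi^\theta_{a,b}=\exp\Big(\sum_{a<\log\ell\le b}\frac{T_\ell S_\ell-I}\ell\Big).
\]
These are positive contractions on $L^q(\TT\times\RR)$, and $\Pi^1_{a,b}=\Pi_{a,b}$. All constants will be independent of $\theta$.

\subsection{Sparse functions}
We begin with the inequality that determines the critical exponent.

\begin{lemma}\label{lem:chain}
If $g_1,\ldots,g_J\in L^q(\TT)$ are nonnegative and have disjoint supports, then
\[
\sum_{i=1}^{J-1}\langle T_\ell g_i,g_{i+1}^{q-1}\rangle\le w_q\sum_{i=1}^J\|g_i\|^q.
\]
\end{lemma}

\begin{proof}
The identity contributes nothing, so we may assume that $T_\ell=R_\ell=:R$. Then $\langle Rg_i,g_{i+1}^{q-1}\rangle=\int R(g_i)R(g_{i+1}^{q-1})$, and we argue pointwise. Let $b=\sum_iR(g_i^q)$. We may assume that $b>0$. Put $\beta_i=R(g_i^q)/b$ and $\pi_i=R(\ind{g_i>0})$, so that $\sum_i\beta_i=1$ and $\sum_i\pi_i\le1$.

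For $s,t\ge0$ we have $s^{1/q}t^{1/q'}\le w_q^{1/2}(s+t)$, by the weighted arithmetic--geometric mean inequality. With $y_i=\pi_i+\beta_i$, H\"older's inequality gives
\[
R(g_i)R(g_{i+1}^{q-1})\le b\cdot\pi_i^{1/q'}\beta_i^{1/q}\cdot\pi_{i+1}^{1/q}\beta_{i+1}^{1/q'}\le b\,w_q\,y_iy_{i+1}.
\]
Since $\sum_iy_i\le2$, we have
\[
\sum_iy_iy_{i+1}\le\Big(\sum_{i\text{ odd}}y_i\Big)\Big(\sum_{i\text{ even}}y_i\Big)\le1.
\]
It remains to note that $\int b=\sum_i\|g_i\|^q$.
\end{proof}

We call $G\ge0$ on $\TT\times\RR$ \emph{$(t,\vartheta)$-sparse} if, for every $x\in\TT$ and every half-open interval $Z$ of length $t$, the set $\{u\in Z:G(x,u)>0\}$ can be covered by at most $\vartheta t$ intervals of length one.

\begin{lemma}\label{lem:decay}
There are $\lambda,\vartheta\in(0,1/2)$ and $t_*\ge1$, depending only on $q$, such that for every $t\ge t_*$ and every $(t,\vartheta)$-sparse $G$ we have
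\[
\|\Pi^\theta_{t,e^\lambda t}G\|\le e^{-\lambda/q}\|G\|.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:w} we can write $1-w_q=1/q+3\varepsilon$ with $\varepsilon>0$. Choose $\lambda\in(0,1/2)$ with $2(2\lambda)^{q-1}\le\varepsilon$, and an integer $J\ge2/\varepsilon$. By \eqref{eq:p2} we can choose $t_*$ so that $m=m_{t,e^\lambda t}$ satisfies
\[
\lambda/(1+q\varepsilon)\le m\le2\lambda\qquad\text{for }t\ge t_*.
\]
All sums over $\ell$ in this proof are over $t<\log\ell\le e^\lambda t$. Let $V=m^{-1}\sum_\ell\ell^{-1}T_\ell S_\ell$, and assume that $\|G\|=1$. We claim that, if $\vartheta$ is small enough, then
\begin{equation}\label{eq:range}
\langle VG,G^{q-1}\rangle\le w_q+\varepsilon.
\end{equation}

For each $\ell$ write $G=G'_\ell+G''_\ell$, where $G''_\ell$ is the restriction of $G$ to the set of $(x,u)$ such that $G(x,u+i\log\ell)>0$ for some integer $i$ with $1\le|i|\le J$. For fixed $x,u,i$ the points $u+i\log\ell$ lie in an interval of length less than $Jt$. There the support of $G(x,\cdot)$ is covered by at most $J\vartheta t$ unit intervals. By \eqref{eq:p1}, the primes for which $u+i\log\ell$ falls into a given unit interval satisfy $\sum1/\ell\lesssim1/t$. Summing over these intervals and over $i$, we obtain
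\begin{equation}\label{eq:bad}
\sum_\ell\frac{\|G''_\ell\|^q}\ell\le CJ^2\vartheta
\end{equation}
with an absolute constant $C$.

Now fix $\ell$ and $u\in[0,\log\ell)$, and let $g_i=G'_\ell(\cdot,u+i\log\ell)$ for $i\in\ZZ$. Any $J$ consecutive functions $g_i$ have disjoint supports. Cut $\ZZ$ into blocks of $J$ consecutive integers, apply Lemma \ref{lem:chain} in each block, and bound each term that links two blocks by $\|g_i\|\|g_{i+1}\|^{q-1}$. Averaging over the $J$ possible positions of the cuts and using H\"older's inequality, we get
\[
\sum_{i\in\ZZ}\langle T_\ell g_i,g_{i+1}^{q-1}\rangle\le(w_q+1/J)\sum_{i\in\ZZ}\|g_i\|^q.
\]
Integration in $u$ gives $\langle T_\ell S_\ell G'_\ell,(G'_\ell)^{q-1}\rangle\le w_q+\varepsilon/2$. Since $\|G_\ell''\|\le1$ and $q\le2$, it follows that
\[
\langle T_\ell S_\ell G,G^{q-1}\rangle\le w_q+\varepsilon/2+2\|G''_\ell\|^{q-1}.
\]
We average with the weights $1/(m\ell)$. By Jensen's inequality and \eqref{eq:bad}, the last term contributes at most $2(CJ^2\vartheta/m)^{1/q'}$. This is at most $\varepsilon/2$ for small $\vartheta=\vartheta(q)$, which proves \eqref{eq:range}.

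For $a,b\ge0$ and $1<q\le2$ we have $(a+b)^q\le a^q+qa^{q-1}b+b^q$. Hence \eqref{eq:range} gives $\|G+mVG\|^q\le1+qm(w_q+\varepsilon)+m^q$, and so
\[
\|G+mVG\|\le1+m(w_q+\varepsilon)+m^q.
\]
Finally, $\Pi^\theta_{t,e^\lambda t}=e^{-m}e^{mV}$, the operator $V$ is a contraction, and $m\le1$. Therefore
\begin{align*}
\|\Pi^\theta_{t,e^\lambda t}G\|&\le e^{-m}\big(\|G+mVG\|+m^2\big)\le e^{-m}\big(1+m(w_q+2\varepsilon)\big)\\
&\le e^{-m(1/q+\varepsilon)}\le e^{-\lambda/q}.\qedhere
\end{align*}
\end{proof}

\subsection{The estimate for a single block}
For $F\ge0$ and $h>0$ let
\[
Q_hF(x,u)=\frac1h\int_{u-h/2}^{u+h/2}F(x,v)\dif v,\qquad[F]_h(x)=\sup_{u\in\RR}Q_hF(x,u).
\]
The operator $Q_h$ commutes with every $\Pi^\theta_{a,b}$. By H\"older's inequality
\begin{equation}\label{eq:trivial}
\|[F]_h\|\le h^{-1/q}\|F\|.
\end{equation}

\begin{proposition}\label{prop:local}
For every $\kappa>0$, all $1/2\le h\le U$ and all $F\ge0$ we have
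\begin{equation}\label{eq:local}
\big\|[\Pi^\theta_{h,U}F]_h\big\|\lesssim(U/h)^\kappa U^{-1/q}\|F\|.
\end{equation}
\end{proposition}

\begin{proof}
Fix $L_1\ge1$, and let $\mathbf N$ be the best constant in \eqref{eq:local} among all pairs with $U/h\le L_1$. It is finite by \eqref{eq:trivial}. We shall bound it independently of $L_1$. Take $\lambda,\vartheta,t_*$ from Lemma \ref{lem:decay}, put $\Lambda=8/\vartheta$, and choose $M\ge2t_*$ so large that
\begin{equation}\label{eq:M}
12\Lambda M^{-\kappa}(1-e^{-\lambda\kappa})^{-1}\le1/2.
\end{equation}
If $U\le Mh$, then \eqref{eq:trivial} gives \eqref{eq:local} with the constant $M^{1/q}$. Suppose that $Mh<U\le L_1h$. Let $t_i=e^{i\lambda}Mh$, and let $n$ be the largest index with $t_n\le U$.

We construct functions $G_0,\ldots,G_n$, starting with $G_0=\Pi^\theta_{h,t_0}F$. Suppose that $G_i$ is given and $i<n$. Partition $\RR$ into cells of length $h$, and arrange consecutive cells into groups of total length $h\lceil t_i/h\rceil\in[t_i,2t_i]$. Call a cell \emph{heavy at $x$} if the average of $G_i(x,\cdot)$ over the cell exceeds $\Lambda$ times its average over the group. Write $G_i=G_i^\sharp+G_i^\flat$, where $G_i^\sharp(x,\cdot)$ is the restriction of $G_i(x,\cdot)$ to the cells heavy at $x$. Then put
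\[
G_{i+1}=\Pi^\theta_{t_i,t_{i+1}}G_i^\sharp.
\]

Each group contains at most $2t_i/(\Lambda h)$ heavy cells. An interval of length $t_i$ meets at most two groups, and each cell is covered by $\lceil h\rceil\le2h$ unit intervals. Thus $G_i^\sharp$ is $(t_i,\vartheta)$-sparse, and Lemma \ref{lem:decay} yields
\begin{equation}\label{eq:Gi}
\|G_i\|\le e^{-i\lambda/q}\|F\|\qquad(0\le i\le n).
\end{equation}
By construction we also have
\begin{equation}\label{eq:dec}
\Pi^\theta_{h,U}F=\sum_{i<n}\Pi^\theta_{t_i,U}G_i^\flat+\Pi^\theta_{t_n,U}G_n.
\end{equation}

The interval $(u-h/2,u+h/2)$ meets at most two cells, and their groups lie in $[u-3t_i,u+3t_i]$. Hence $Q_hG_i^\flat\le12\Lambda\,Q_{6t_i}G_i$. We apply the positive operator $\Pi^\theta_{t_i,U}$ to this inequality. An average over an interval of length $6t_i$ is the mean of six averages over intervals of length $t_i$, so
\[
[\Pi^\theta_{t_i,U}G_i^\flat]_h\le12\Lambda\,[\Pi^\theta_{t_i,U}G_i]_{t_i}.
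\]
By the definition of $\mathbf N$ and \eqref{eq:Gi}, the right side has norm at most
\[
12\Lambda\mathbf N(U/t_i)^\kappa U^{-1/q}\|F\|=12\Lambda\mathbf NM^{-\kappa}e^{-i\lambda\kappa}(U/h)^\kappa U^{-1/q}\|F\|.
\]
For the last term in \eqref{eq:dec} we use \eqref{eq:trivial}, \eqref{eq:Gi} and $t_n>U/e$ to get
\[
\big\|[\Pi^\theta_{t_n,U}G_n]_h\big\|\le(he^{n\lambda})^{-1/q}\|F\|\le(eM)^{1/q}U^{-1/q}\|F\|.
\]
Adding these bounds and using \eqref{eq:M}, we conclude that $\mathbf N\le\mathbf N/2+(eM)^{1/q}$. Thus $\mathbf N\le2(eM)^{1/q}$, as required.
\end{proof}

\subsection{An almost orthogonality principle}
We now sum over the blocks. The telescoping differences in \eqref{eq:energy} take the place of the Littlewood--Paley inequality used in \cite{Ca,BMSW}.

\begin{proposition}\label{prop:global}
For every $\kappa>0$, all $j\in\NN$ and all $f\ge0$ we have
\[
\Big\|\sup_{U\in\DD_j}\sup_{u\in\RR}K_{U,2^{-j}U}f(\cdot,u)\Big\|\lesssim2^{3\kappa j}\|f\|.
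\]
\end{proposition}

\begin{proof}
Let $L=2^j$. Fix $U\in\DD_j$, and put $h=U/L$, $g=P_hf$ and $m=m_{h,U}\lesssim j$. Sums over $\ell$ are over $h<\log\ell\le U$, and we omit the subscripts $h,U$ from $B$ and $\Pi^\theta$. Let $\psi(u)=(1+u^2)^{-1}$ and $F=g\otimes\psi_h$. Since $\varphi_h\lesssim Q_h\psi_h$, we have
\begin{equation}\label{eq:K}
\sup_uK_{U,h}f(\cdot,u)\lesssim[B\Pi^1F]_h.
\end{equation}

Define $b_\ell=\max\{R_\ell g-(1+\kappa)g,0\}$. For $a,b\ge0$ the quantity $a^q-b^q-qb^{q-1}(a-b)$ is nonnegative, and by homogeneity it is $\gtrsim b^q$ when $b>(1+\kappa)a$. Take $a=g$ and $b=R_\ell g$ and integrate. The linear term has integral zero, so $\|b_\ell\|^q\lesssim\|g\|^q-\|R_\ell g\|^q$. By \eqref{eq:energy},
\begin{equation}\label{eq:eU}
\mathcal E_U:=\sum_\ell\frac{\|b_\ell\|^q}\ell\lesssim j\big(\|P_{U/L}f\|^q-\|P_Uf\|^q\big),\qquad\text{whence}\qquad\sum_{U\in\DD_j}\mathcal E_U\lesssim j^2\|f\|^q.
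\end{equation}

Consider the positive operators
\[
\Gamma^\theta=\exp\Big(\sum_\ell\frac{\big(\theta R_\ell+(1-\theta)(1+\kappa)I\big)S_\ell-I}\ell\Big),\qquad\theta\in[0,1].
\]
We have $\Gamma^1=\Pi^1$, and
\[
\Gamma^\theta=e^{\kappa(1-\theta)m}\exp\Big(\kappa(1-\theta)\sum_\ell\frac{S_\ell-I}\ell\Big)\Pi^\theta.
\]
The middle factor is convolution in $u$ with a probability measure, and $e^{\kappa m}\lesssim L^\kappa$. Therefore
\begin{equation}\label{eq:gamma}
[\Gamma^\theta G]_h\lesssim L^\kappa[\Pi^\theta G]_h\qquad\text{for all }G\ge0.
\end{equation}
Put
\[
H=\sum_\ell\frac1\ell S_\ell(b_\ell\otimes\psi_h),\qquad H'=\sum_\ell\frac{\log\ell}\ell S_\ell(b_\ell\otimes\psi_h).
\]
Differentiating in $\theta$ and using $R_\ell g-(1+\kappa)g\le b_\ell$, we find that $\partial_\theta\Gamma^\theta F\le\Gamma^\theta H$. Hence
\[
B\Pi^1F\le\Gamma^0BF+\int_0^1\Gamma^\theta BH\dif\theta.
\]
By \eqref{eq:p1} and $h\ge1/2$ we have
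\begin{equation}\label{eq:density}
\sum_\ell\frac{\log\ell}\ell\psi_h(u-\log\ell)\lesssim1\qquad(u\in\RR).
\end{equation}
Thus $BF(x,u)\le Cg(x)+H'(x,u)$. The operator $\Pi^0$ acts only in $u$ and preserves constants. So \eqref{eq:K} and \eqref{eq:gamma} imply
\begin{equation}\label{eq:point}
\sup_uK_{U,h}f(\cdot,u)\lesssim L^\kappa(P_*f+Z_U),\qquad Z_U=[\Pi^0H']_h+\int_0^1[\Pi^\theta BH]_h\dif\theta.
\end{equation}

For any nonnegative $c_\ell\in L^q(\TT)$, Jensen's inequality and \eqref{eq:density} give
\[
\Big\|\sum_\ell\frac{\log\ell}\ell S_\ell(c_\ell\otimes\psi_h)\Big\|^q\lesssim\sum_\ell\frac{\log\ell}\ell\|c_\ell\|^q.
\]
In particular $\|H'\|^q\lesssim U\mathcal E_U$, and $\|B(c\otimes\psi_h)\|^q\lesssim U\|c\|^q$ for every $c\ge0$. The second bound yields
\[
\|BH\|\lesssim U^{1/q}\sum_\ell\frac{\|b_\ell\|}\ell\le U^{1/q}m^{1/q'}\mathcal E_U^{1/q}.
\]
By Proposition \ref{prop:local} we obtain $\|Z_U\|^q\lesssim L^{\kappa q}j^{q-1}\mathcal E_U$. Together with \eqref{eq:eU} this shows that
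\[
\Big\|\sup_{U\in\DD_j}Z_U\Big\|^q\le\sum_{U\in\DD_j}\|Z_U\|^q\lesssim L^{\kappa q}j^{q+1}\|f\|^q.
\]
The proposition follows from \eqref{eq:point} and \eqref{eq:doob}, since $j^{1+1/q}\lesssim L^\kappa$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:1} and Theorem \ref{thm:3}}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The range $p\ge2$ was treated in Section \ref{sec:4}. Let $p_0<q<p<2$, and define $s\in(0,1)$ by $1/p=(1-s)/q+s/2$. The operators $K_{U,h}$ are positive and $K_{U,U}=0$. So Proposition \ref{prop:global}, applied to $|f|$ with the indices $j$ and $j-1$, gives $\|\calD_j\|_{L^q\to L^q}\lesssim2^{3\kappa j}$ for every $\kappa>0$. The operator $\calD_j$ is sublinear, and Marcinkiewicz interpolation with Proposition \ref{prop:L2} yields
\[
\|\calD_j\|_{L^p\to L^p}\lesssim2^{3\kappa(1-s)j}\big(j^{3/2}2^{-\sigma j}\big)^s.
\]
If $\kappa$ is small enough, this is summable in $j$. Lemma \ref{lem:red} completes the proof.
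\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
We may assume that $p<\infty$. If $g$ is a trigonometric polynomial, then $R_ng=\int g$ for all large $n$, and $F_Ng\to\int g$ by the equidistribution of the Farey fractions. By \eqref{eq:farey}, both
\[
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\Big|R_nf-\int_\TT f\Big|\qquad\text{and}\qquad\limsup_{N\to\infty}\Big|F_Nf-\int_\TT f\Big|
\]
are therefore $\lesssim A_*(f-g)+\|f-g\|_{L^1}$. By Theorem \ref{thm:1} their $L^p$ norms are $\lesssim\|f-g\|_{L^p}$, which can be made arbitrarily small.
\end{proof}

\end{document}
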